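\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newcommand{\rn}{\mathbb R^n}
\newcommand{\tr}{\mathbb R}
\newcommand{\sn}{\mathbb S^{n-1}}
\newcommand{\sm}{\mathbb S^{n-2}}
\newcommand{\di}{\int_{\rn}\int_{\rn}}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}

\title[Chord power integrals of different orders]{Sharp inequalities between chord power integrals of different orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

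\begin{document}

\begin{abstract}
A conjecture going back to Di Castro, Novaga, Ruffini and Valdinoci states that, for $0<s<t<1$, balls maximize the fractional $s$-perimeter among sets of given fractional $t$-perimeter. We prove it for convex bodies in all sufficiently large dimensions, with a threshold that does not depend on $s$ and $t$. This arranges the chord isoperimetric inequalities between volume and surface area into one monotone family, and gives a sharp Sobolev inequality between two fractional seminorms of a log-concave function. The part of the proof that treats small orders applies to all measurable sets, and for $2\le n\le10$ it covers all orders.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$. For $s\in(0,1)$, the {\it fractional $s$-perimeter} of a measurable set $E\subset\rn$ is
\[
P_s(E)=\int_E\int_{\rn\setminus E}\frac{dx\,dy}{|x-y|^{n+s}}.
\]
We write $B^n$ for the unit ball, $\omega_n$ for its volume, and $E^\star$ for the centered ball with the same volume $|E|$ as $E$. The following result is due to Almgren and Lieb \cite{AL}, and its equality case to Frank and Seiringer \cite{FS}.
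\vskip 5pt

\noindent{\bf Fractional isoperimetric inequality:} If $0<|E|<\infty$, then
\begin{equation}\label{iso}
P_s(E)\ge P_s(E^\star),
\end{equation}
with equality if and only if $E$ is a ball up to a null set.
\vskip 5pt

For a convex body $K$, fractional perimeters are chord power integrals \cite{Qin}. With $X_K(y,u)$ the length of $K\cap(y+\tr u)$,
\begin{equation}\label{chord}
I_{1-s}(K):=\frac1{n\omega_n}\int_{\sn}\int_{u^\perp}X_K(y,u)^{1-s}\,dy\,du=\frac{s(1-s)}{n\omega_n}P_s(K).
\end{equation}
In this form \eqref{iso} is one of the chord isoperimetric inequalities of Zhang \cite{Zh}. Ba\^eta and Cai \cite{BC} developed the functional counterparts of this family, the {\it chord Sobolev inequalities}. Each of these results compares one order with the volume or with a Lebesgue norm. The comparison of two orders with each other is the subject of the following conjecture.
\vskip 5pt

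\noindent{\bf Conjecture:} For $0<s<t<1$, $0<|E|<\infty$ and $P_t(E)<\infty$,
\begin{equation}\label{conj}
\Big(\frac{P_s(E)}{P_s(B^n)}\Big)^{\frac1{n-s}}\le\Big(\frac{P_t(E)}{P_t(B^n)}\Big)^{\frac1{n-t}},
\end{equation}
with equality only for balls.
\vskip 5pt

The problem was raised by Di Castro, Novaga, Ruffini and Valdinoci \cite{DNRV}, who showed that optimal sets exist. Alberti, Cozzi, Massaccesi and Mirmina \cite{ACMM} stated the conjecture in this form and proved it for small $C^1$ perturbations of a ball. The endpoint $t=1$, where $P_t$ is replaced by the perimeter, is a problem of Maz$'$ya \cite{Ma}. It was solved for $n=2$ by Frank and Ivanisvili \cite{FI} and by Lin, Yang, Yang, Yuan and Zhang \cite{LYYYZ}, and for $n=3$ by Fan, Li and Zhang \cite{FLZ}. The difficulty is that both sides of \eqref{conj} decrease under symmetrization.

Our main result proves the conjecture for convex bodies in high dimensions.

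\begin{ThmA}
There is an absolute constant $n_0$ such that, for $n\ge n_0$, $0<s<t<1$ and every convex body $K\subset\rn$,
\[
\Big(\frac{I_{1-s}(K)}{I_{1-s}(B^n)}\Big)^{\frac1{n-s}}\le\Big(\frac{I_{1-t}(K)}{I_{1-t}(B^n)}\Big)^{\frac1{n-t}}.
\]
Equality holds if and only if $K$ is a ball.
\end{ThmA}

As $s\to0$ and $t\to1$, the two sides tend to the radii of the balls with the volume and the surface area of $K$. Theorem A thus joins the two sides of the classical isoperimetric inequality by a monotone family.

The main argument requires $s\ge1/\log n$. Smaller orders are treated by a second argument, which does not use convexity. Let
\[
\tau_n=1\quad\text{for }2\le n\le10,\qquad \tau_n=\frac1{\log(2\sqrt n)}\quad\text{for }n\ge11.
\]

\begin{ThmB}
Let $n\ge2$, $0<s<t<1$ and $t\le\tau_n$. Then \eqref{conj} holds for every measurable $E\subset\rn$ with $0<|E|<\infty$ and $P_t(E)<\infty$. Equality holds if and only if $E$ is a ball up to a null set.
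\end{ThmB}

Both theorems have a functional form. Here $W^{t,1}(\rn)$ is the space of integrable functions for which the right-hand side of \eqref{sob} is finite.

\begin{ThmC}
Let $0<s<t<1$, $p=\frac{n-s}{n-t}$ and $f\in W^{t,1}(\rn)$. Suppose that $n\ge n_0$ and $f$ is log-concave, or that $t\le\tau_n$. Then
\begin{equation}\label{sob}
\Big(\di\frac{|f(x)-f(y)|^p}{|x-y|^{n+s}}dx\,dy\Big)^{\frac1p}\le\frac{(2P_s(B^n))^{1/p}}{2P_t(B^n)}\di\frac{|f(x)-f(y)|}{|x-y|^{n+t}}dx\,dy.
\end{equation}
Equality holds if and only if $f=c1_B$ almost everywhere, for a constant $c$ and a ball $B$.
\end{ThmC}

These results do not settle the whole conjecture. For $t>\tau_n$ they leave open the non-convex sets in dimensions $n\ge11$, and the convex bodies in the finitely many dimensions $11\le n<n_0$. We have not computed $n_0$, and our estimates would give a very large value.

To prove Theorem A we split both functionals over directions $u$, in two different ways. The $s$-perimeter is split into chords parallel to $u$, as in \eqref{chord}. The $t$-perimeter is split into anisotropic perimeters with a kernel $J_u$, chosen so that the ball remains a critical point for each $u$ separately. Symmetrization about the axis $u$ now preserves the first functional and decreases the second. This is done in Section \ref{sec-red}. In Section \ref{sec-rev} we prove the resulting inequality for bodies of revolution by a calibration, whose error is absorbed by its own remainder when $n$ is large. Section \ref{sec-small} treats small orders, and Section \ref{sec-proofs} completes the proofs.

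\section{Preliminaries}

General references are Schneider \cite{Sch} for convex bodies and Lieb and Loss \cite{LL} for rearrangements. We write $x=(x',x_n)\in\tr^{n-1}\times\tr$.

\subsection{Deficits}
For $0<|E|<\infty$, let
\[
\cD_s(E)=\frac1{n-s}\Big(\frac{P_s(E)}{P_s(E^\star)}-1\Big)\ge0.
\]
This quantity is invariant under dilations of $E$. For a convex body it is continuous in $s$, by \eqref{chord}. We shall prove that it is non-decreasing in $s$, which is stronger than \eqref{conj}.

\subsection{Nonlocal perimeters and calibrations}
Let $J\ge0$ be even and integrable outside every neighborhood of the origin. Set
\[
P_J(F)=\int_F\int_{\rn\setminus F}J(x-y)\,dy\,dx .
\]
The next lemma is a form of the calibration of nonlocal perimeters by foliations; see Cabr\'e \cite{Cab}, and \cite{FS} for the related Hardy inequality.

\begin{lem}\label{cal}
Let $\Theta:\rn\to[0,\infty]$ vanish only at the origin. Suppose that, for $0<c<\infty$, the set $C_c=\{\Theta<c\}$ is open and convex and $\{\Theta=c\}\subset\partial C_c$. Let
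\[
H_\Theta(x)=\int_{\{v:\ x+v\notin C_{\Theta(x)},\ x-v\notin C_{\Theta(x)}\}}J(v)\,dv .
\]
If $|F|<\infty$ and $\Theta$ is finite on $F$, then
\[
P_J(F)=\int_FH_\Theta\,dx+2\int_F\int_{\{y\notin F:\ \Theta(y)<\Theta(x)\}}J(x-y)\,dy\,dx .
\]
\end{lem}

\begin{proof}
By monotone convergence we may assume that $J$ is integrable. At most one of the points $x\pm v$ lies in $C_{\Theta(x)}$, so $H_\Theta(x)=\int\operatorname{sgn}(\Theta(y)-\Theta(x))J(x-y)\,dy$. Integrate over $x\in F$. The contribution of $F\times F$ vanishes by antisymmetry, and the rest gives the formula.
\end{proof}

\subsection{Symmetrization}\label{sym}
By a {\it body of revolution} we mean a convex body
\[
F=\{x:\ |x'|\le r_0,\ |x_n|\le h(x')\}
\]
with $h$ radial. Given a convex body $K$, apply Steiner symmetrization in the direction $e_n$, and then replace each section orthogonal to $e_n$ by the centered ball of the same measure. By Brunn's theorem the result is a body of revolution $F$, and $2h$ is equimeasurable with $X_K(\cdot,e_n)$. If $J(v)$ is a non-increasing function of $|v'|$ and of $|v_n|$, then
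\begin{equation}\label{riesz}
P_J(K)\ge P_J(F).
\end{equation}
Indeed, for integrable $J$ we have $P_J(K)=|K|\,\|J\|_1-\int_K\int_KJ(x-y)$, and \eqref{riesz} follows from the Riesz rearrangement inequality \cite[Theorem 3.7]{LL}, applied on pairs of lines and then on pairs of hyperplanes. In general, use $\min\{J,k\}$ and let $k\to\infty$.

\section{Reduction to bodies of revolution}\label{sec-red}

Let $n\ge5$, $0<s<t<1$ and $\eps=t-s$. Let $T$ be a real random variable with density proportional to $(1+x^2)^{-(n-\eps)/2}$. For $v=(v',a)$ and $\rho=|v'|$, define
\begin{equation}\label{J}
J(v)=\frac{\Lambda}{|\sm|}\,\frac{\E|a-\rho T|^{s-1}}{|v|^{2t}\rho^{\,n-1-\eps}},\qquad
\Lambda=\frac{2^tt}{\beta\,\E|T|^{-\eps}},\qquad \beta=\int_\tr|w|^{-t}|w-1|^{s-1}dw .
\end{equation}
In the coordinates $v=\rho(\sigma,w)$, with $d\bar\sigma$ the uniform probability measure on $\sm$,
\begin{equation}\label{Jcoord}
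J(v)\,dv=\Lambda\,\rho^{-1-t}(1+w^2)^{-t}\,\E|w-T|^{s-1}\,d\rho\,dw\,d\bar\sigma .
\end{equation}
The kernel is chosen so that \eqref{H0} below holds. That a positive kernel can do this reflects the positive definiteness of $|x_n|^{-s}|x|^{-\eps}$, as in Koldobsky's theory of intersection bodies \cite{Ko}.

\begin{lem}\label{kernel}
The kernel $J$ is homogeneous of degree $-n-t$, integrable on $\sn$, and non-increasing in $\rho$ and in $|a|$. For $\Theta(x)=|x|$, the function $H_\Theta$ equals
\begin{equation}\label{H0}
H_0(x)=|x_n|^{-s}|x|^{-\eps}.
\end{equation}
\end{lem}

\begin{proof}
Up to a constant,
\[
J(v)=|v|^{-2t}\int_\tr|a-\lambda|^{s-1}(\rho^2+\lambda^2)^{-\frac{n-\eps}2}d\lambda .
\]
A convolution of symmetric non-increasing functions on $\tr$ is symmetric and non-increasing. This gives the monotonicity, and the homogeneity is clear.

The integral defining $H_\Theta(x)$ is over $\{|v|^2\ge2|x\cdot v|\}$, that is, over $\rho\ge2|x'\cdot\sigma+x_nw|/(1+w^2)$. By \eqref{Jcoord},
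\begin{align*}
H_\Theta(x)&=\frac{\Lambda}{2^tt}\,\E\int\!\!\int|x'\cdot\sigma+x_nw|^{-t}|w-T|^{s-1}dw\,d\bar\sigma\\
&=\frac{\Lambda\beta}{2^tt}\,|x_n|^{-s}\,\E\int|x\cdot(\sigma,T)|^{-\eps}d\bar\sigma .
\end{align*}
By the choice of the law of $T$, the last expectation is a constant multiple of $\int_{\sn}|x\cdot u|^{-\eps}du$. It therefore equals $|x|^{-\eps}\E|T|^{-\eps}$, which proves \eqref{H0}. Finally, $H_0(e_n)<\infty$ shows that $J$ is integrable on $\{|v|\ge2\}$, and hence on $\sn$.
\end{proof}

For a body of revolution, let
\[
M(F)=\int_F|x_n|^{-s}dx=\frac2{1-s}\int_{|x'|\le r_0}h^{1-s}dx' .
\]
Lemma \ref{cal} and polar coordinates give
\begin{equation}\label{ball}
P_J(B^n)=\int_{B^n}H_0\,dx=\frac{n-s}{n-t}M(B^n).
\end{equation}
The following proposition is the main step. It is proved in Section \ref{sec-rev}.

\begin{prop}\label{key}
There is an absolute constant $n_0\ge11$ with the following property. For $n\ge n_0$ and $1/\log n\le s<1$ there is $\eps_0=\eps_0(n,s)>0$ such that, if $0<\eps<\eps_0$, then every body of revolution with $|F|=\omega_n$ satisfies
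\begin{equation}\label{keyineq}
P_J(F)-M(F)\ge P_J(B^n)-M(B^n)=\frac{\eps}{n-t}M(B^n).
\end{equation}
\end{prop}

\begin{cor}\label{large}
For $n\ge n_0$ and a convex body $K\subset\rn$, the function $s\mapsto\cD_s(K)$ is non-decreasing on $[1/\log n,1)$.
\end{cor}

\begin{proof}
Assume that $|K|=\omega_n$, and let $0<t-s<\eps_0(n,s)$. Let $J_u$ be the kernel $J$ rotated to have axis $u$. By Section \ref{sym} and Proposition \ref{key},
\[
P_{J_u}(K)-P_J(B^n)\ge\frac{2^s}{1-s}\int_{u^\perp}X_K(y,u)^{1-s}dy-M(B^n).
\]
The average of $J_u$ over $u\in\sn$ is a multiple of $|v|^{-n-t}$. Averaging and using \eqref{chord}, we get
\[
P_J(B^n)\Big(\frac{P_t(K)}{P_t(B^n)}-1\Big)\ge M(B^n)\Big(\frac{P_s(K)}{P_s(B^n)}-1\Big).
\]
By \eqref{ball}, this says that $\cD_t(K)\ge\cD_s(K)$. Since it holds for every $s$ and all $t>s$ close to $s$, continuity gives the claim.
\end{proof}

\section{The inequality for bodies of revolution}\label{sec-rev}

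In this section $c$ and $C$ denote positive absolute constants, and the constants implied by $\asymp$ and $O(\cdot)$ are absolute. We assume that $n$ exceeds an absolute constant, that
\[
\delta:=\frac1{\log n}\le s<1,
\]
and that $\eps$ is small in terms of $n$ and $s$ only. The body of revolution $F$ has volume $\omega_n$ and equatorial radius $r_0$. We shall use the bound
\begin{equation}\label{MB}
M(B^n)\le\frac{2\omega_{n-1}}{1-s}\le\frac{C\sqrt n\,\omega_n}{1-s}.
\end{equation}

\begin{lem}
We have
\begin{equation}\label{Lambda}
\Lambda=2^{s-1}s\eps\Big(1-\eps\Big(\frac{\log n}2+\frac1{1-s}+O(1)\Big)\Big)
\end{equation}
and
\begin{equation}\label{Tbound}
\Big(|a|+\frac{C\rho}{\sqrt n}\Big)^{s-1}\le\E|a-\rho T|^{s-1}\le|a|^{s-1}\Big(1+\frac{C\rho}{s\sqrt n\,|a|}\Big).
\end{equation}
\end{lem}

\begin{proof}
The density of $\sqrt n\,T$ is at most $C(1+x^2)^{-2}$. Hence $\E|T|\le C/\sqrt n$ and $\E|T|^{-\eps}=1+\eps(\frac12\log n+O(1))$. In terms of the beta function,
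\[
\beta=\mathrm B(1-t,s)+\mathrm B(s,\eps)+\mathrm B(1-t,\eps)=\frac2\eps+\frac2s+\frac2{1-s}+O(1).
\]
Together with $t=s(1+\eps/s)$, this gives \eqref{Lambda}.

The lower bound in \eqref{Tbound} is Jensen's inequality. For the upper bound, let $X=\rho T/a$. If $X\notin[\frac12,2]$, then $|1-X|^{s-1}\le1+2|X|$. On $[\frac12,2]$ the density of $X$ is at most $C\rho/(\sqrt n|a|)$, and $|1-x|^{s-1}$ has integral at most $2/s$.
\end{proof}

\subsection{Flat bodies}

\begin{lem}\label{flat}
If $r_0^2\ge1+\delta^2$, then \eqref{keyineq} holds.
\end{lem}

\begin{proof}
The body contains a double cone of volume $\frac2n\omega_{n-1}r_0^{n-1}h(0)$. Therefore
\[
h\le h(0)\le nr_0^{1-n}\le n^{-4}.
\]
For $h_1,h_2\ge0$, the symmetric difference of $[-h_1,h_1]$ and $[-h_2,h_2]+a$ has measure at least $\min\{|a|,2h_1\}+\min\{|a|,2h_2\}$. Hence $|F\setminus(F+v)|\ge\int\min\{|a|,2h\}\,dx'$, and \eqref{Jcoord} gives
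\[
P_J(F)\ge\frac{\Lambda}{t(1-t)}\int(2h)^{1-t}dx'\int_\tr\frac{|w|^t\,\E|w-T|^{s-1}}{(1+w^2)^t}\,dw .
\]
By \eqref{Tbound}, the last integral is at least $2\int_1^\infty w^{-1-\eps}(1-2/w)\,dw\ge\frac2\eps-4$. Using \eqref{Lambda} and $1/s\le\log n$, we obtain
\[
P_J(F)\ge(1-2\eps\log n)\,n^{4\eps}M(F)\ge(1+\eps)M(F).
\]
Finally, $h\le1$ and \eqref{MB} give $M(F)\ge\omega_n/(1-s)\ge M(B^n)/(n-t)$.
\end{proof}

\subsection{The calibration}
From now on, $r_0^2<1+\delta^2$. Put $R=\sqrt{1+2\delta^2}$ and
\[
\cR=\int_F\int_{\{y\notin F:\ |y|<|x|\}}J(x-y)\,dy\,dx .
\]
Concentric balls alone give $P_J(F)=\int_FH_0+2\cR$. Far from the origin, the factor $|x|^{-\eps}$ in $H_0$ loses too much. We truncate it by means of a second foliation.

\begin{lem}\label{capsule}
We have
\[
P_J(F)\ge\int_F|x_n|^{-s}\min\{|x|,R\}^{-\eps}dx+\tfrac25\cR .
\]
\end{lem}

\begin{proof}
Let $\Theta(x)=|x|$ for $|x|<R$, let $\Theta(x)=R+|x_n|-\sqrt{R^2-|x'|^2}$ for $|x'|<R\le|x|$, and let $\Theta=\infty$ elsewhere. The sublevel sets are balls and the interiors of the sets $RB^n+[-\tau,\tau]e_n$. Write $H_1=H_\Theta$. Then $H_1=H_0$ on $\{|x|<R\}$.

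Let $x\in F$ with $|x|\ge R$ and $x_n>0$, and put $b=\sqrt{R^2-|x'|^2}$. Then $\delta\le b\le x_n$. Seen from $x$, the sublevel set through $x$ is a ball of radius $R$ whose lower half has been moved down by $2(x_n-b)$. Thus, with $b'=\sqrt{R^2-|y'|^2}$,
\begin{equation}\label{H1}
H_1(x)=R^{-\eps}b^{-s}-4\int_b^{x_n}\int_{|y'|<R}J(x'-y',\,2z+b'-b)\,dy'\,dz .
\end{equation}
Let $\rho=|x'-y'|\le4$ and $a=2z+b'-b$. We have $a\ge z\ge\delta$ and $b-b'\le2R\rho/\delta$. Hence $2z/a\le1+\min\{1,4\rho/\delta^2\}$. Since $|v|\ge a$, the upper bound in \eqref{Tbound} gives
\[
J(x'-y',a)\le\frac{\Lambda}{|\sm|}\,\rho^{1+\eps-n}(2z)^{-1-s-2\eps}\big(1+C\min\{1,\rho/\delta^2\}\big).
\]
Integrating over $\rho\le4$ and using \eqref{Lambda}, we find
\begin{align*}
4\int_{|y'|<R}J(x'-y',a)\,dy'&\le sz^{-1-s}\Big(1-\frac\eps2\log n+C\eps\log\frac1\delta\Big)\\
&\le sR^{-\eps}z^{-1-s}\Big(1-\frac\eps4\log n\Big).
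\end{align*}
Insert this in \eqref{H1}. Since $s\log n\ge1$,
\[
H_1(x)\ge R^{-\eps}x_n^{-s}\Big(1+\frac{\eps\log n}4\Big(\Big(\frac{x_n}b\Big)^s-1\Big)\Big)\ge R^{-\eps}x_n^{-s}\Big(1+\frac\eps4\log\frac{x_n}b\Big).
\]
On the other hand, $|x|\le Rx_n/b$, so $H_0(x)\ge R^{-\eps}x_n^{-s}(1-\eps\log\frac{x_n}b)$. Therefore
\[
\tfrac15H_0+\tfrac45H_1\ge|x_n|^{-s}\min\{|x|,R\}^{-\eps}\quad\text{on }F.
\]
Apply Lemma \ref{cal} to the two foliations, with weights $\frac15$ and $\frac45$, and discard the remainder of the second.
\end{proof}

\subsection{A Poincar\'e inequality for the remainder}
In the upper half-space write $x=e^{\eta/n}(\sigma\cos\lambda,\sin\lambda)$, with $\eta\in\tr$, $\lambda\in(0,\frac\pi2)$ and $\sigma\in\sm$. Then
\begin{equation}\label{vol}
dx=\frac{e^\eta\cos^{n-2}\lambda}n\,d\eta\,d\lambda\,d\sigma=\frac{|x'|^n}{n\cos^2\lambda}\,d\eta\,d\lambda\,d\sigma .
\end{equation}
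Let $\nu_0$ be the probability measure on $(0,\frac\pi2)$ with density proportional to $\cos^{n-2}\lambda$, and let $d\nu_s=(\sin\lambda)^{-s}d\nu_0$. The upper half of $F$ has the form $\{\eta\le\varphi(\lambda)\}$. Set $\Psi=e^{\varphi/2}$. The condition $|F|=\omega_n$ becomes
\begin{equation}\label{norm}
\int\Psi^2d\nu_0=1.
\end{equation}

\begin{lem}\label{poincare}
There is a number $\Psi_0\in(0,C]$ such that
\[
\int(\Psi-\Psi_0)^2d\nu_s+\frac1{1-s}\int(\Psi-\Psi_0)^2d\nu_0\le\frac{C\cR}{s\eps\,\omega_n}.
\]
\end{lem}

\begin{proof}
\noindent Step 1: We decompose the interval of latitudes.

Define $\lambda_j$ by $\cos^n\lambda_j=e^{-j}$ for $j\ge1$, and by $\lambda_j=2^{j-1}\lambda_1$ for $j\le0$. Note that $\lambda_1\asymp n^{-1/2}$. Let $L_j=[\lambda_j,\lambda_{j+1}]$ and $L_j^*=L_j\cup L_{j+1}$, and put
\[
\ell_j=|L_j^*|,\qquad k_j=\min\{2^j,1\},\qquad\theta_j=k_j\cos\lambda_j,\qquad\gamma_j=\frac{k_j}{\sqrt n\sin\lambda_j}.
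\]
On $L_j^*$, the functions $\sin\lambda$ and $\cos^n\lambda$ vary by bounded factors. Moreover,
\begin{equation}\label{sizes}
\frac c{\sqrt n}\le\gamma_j\le C,\qquad|L_j|\asymp|L_{j+1}|\asymp\ell_j\asymp\frac{k_j\gamma_j\cos\lambda_j}{\sqrt n},
\end{equation}
and
\begin{equation}\label{masses}
\begin{gathered}
\nu_0(L_j)\asymp2^j,\qquad\nu_s(L_j)\asymp n^{s/2}2^{j(1-s)}\qquad(j\le0),\\
\nu_s(L_j)\le Ce^{-(j-i)/2}\nu_s(L_i)\qquad(0\le i\le j).
\end{gathered}
\end{equation}
For $j\le0$ these facts are immediate. For $j\ge1$, use the variable $\vartheta=-n\log\cos\lambda$. It satisfies $d\vartheta=n\tan\lambda\,d\lambda$, and $d\nu_s$ is proportional to $e^{-(1-1/n)\vartheta}(\sin\lambda)^{-1-s}d\vartheta$.
\vskip 3pt

\noindent Step 2: We bound the kernel from below.

Let $x\in F$ and $y$ have coordinates $(\eta,\lambda,\sigma)$ and $(\eta',\lambda',\sigma')$. Suppose that $\lambda,\lambda'\in L_j^*$ and
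\[
0<d:=\max\Big\{\frac{|\lambda-\lambda'|}{\ell_j},\frac{|\eta-\eta'|}{\theta_j}\Big\}\le1.
\]
Write $r=|x'|\le2$, $r'=|y'|$ and $\zeta_0=dk_j/\sqrt n$. By \eqref{sizes},
\[
\Big|\log\frac r{r'}\Big|\le\frac{C\zeta_0}{\sqrt n},\qquad|x_n-y_n|\le Crd\Big(\ell_j+\frac{k_j}n\Big)\le C\gamma_jr\zeta_0 .
\]
Consider only those $\sigma'$ for which $\zeta=|\sigma-\sigma'|$ lies in $[\zeta_0/2,\zeta_0]$. For these,
\[
\rho^2=|x'-y'|^2=(r-r')^2+rr'\zeta^2=(r'\zeta)^2\big(1+O(1/n)\big),
\]
and $|x-y|\le C\rho$. By \eqref{Lambda} and \eqref{Tbound},
\[
|\sm|\,J(x-y)\ge cs\eps\,\gamma_j^{s-1}(r'\zeta)^{-n-t}.
\]
For uniformly distributed $\sigma'$, the density of $\zeta$ is at least $c\sqrt n\,\zeta^{n-3}$ on $(0,n^{-1/2}]$. Hence
\begin{equation}\label{rate}
\frac{(r')^n}{n\cos^2\lambda'}\int_{\sm}J(x-y)\,d\sigma'\ge\frac{cs\eps\,\gamma_j^{s-1}\zeta_0^{-2-t}}{\sqrt n\cos^2\lambda_j}\ge\frac{cs\eps\,(\sin\lambda)^{-s}}{\ell_j\theta_j\,d^{2+t}}.
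\end{equation}
The last step uses \eqref{sizes} and $\gamma_j^s(\sqrt n/k_j)^t\ge(\sin\lambda_j)^{-s}$.
\vskip 3pt

\noindent Step 3: We sum over the small scales.

For $\xi\in Q=[-1,1]\times[0,1]$, let $D_j(\xi)$ be the integral of $e^\eta d\eta\,d\lambda/\ell_j$ over the set where
\[
\lambda,\ \lambda+\ell_j\xi_1\in L_j^*,\qquad\eta\le\varphi(\lambda),\qquad\eta-\theta_j\xi_2>\varphi(\lambda+\ell_j\xi_1).
\]
The intervals $L_j^*$ have bounded overlap. So \eqref{vol} and \eqref{rate} give
\[
\cR\ge cs\eps\,\omega_n\sum_j\nu_s(L_j)\int_Q\frac{D_j(\xi)}{|\xi|^{2+t}}\,d\xi .
\]
Divide a segment in the $(\lambda,\eta)$-plane that starts in $F$ and ends outside $F$ into $k$ equal parts. One of the parts does the same, and $e^\eta$ changes by a factor of at most $e$ along the segments considered here. Thus $D_j(\xi)\le ekD_j(\xi/k)$. As in Bourgain, Brezis and Mironescu \cite{BBM}, it follows that
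\[
\int_Q\frac{D_j(\xi)}{|\xi|^{2+t}}\,d\xi\ge c\sum_{i\ge0}2^{i(2+t)}\int_{2^{-i}Q}D_j\ge c\sum_{i\ge0}2^{-i(1-t)}\int_QD_j\ge\frac c{1-s}\int_QD_j .
\]
With $\chi_j=\int_QD_j$, we have shown that
\begin{equation}\label{Sigma}
\Sigma:=\sum_j\nu_s(L_j)\chi_j\le\frac{C(1-s)\cR}{s\eps\,\omega_n}.
\end{equation}
\vskip 3pt

\noindent Step 4: We chain the intervals together.

For $\alpha,\alpha'>0$, let
\[
m_j(\alpha,\alpha')=|\alpha^2-\alpha'^2|\min\Big\{1,\frac{|\log(\alpha/\alpha')|}{\theta_j}\Big\}.
\]
This quantity grows with the interval between $\alpha$ and $\alpha'$, and
\begin{equation}\label{mj}
m_j(\alpha,\alpha')\ge\min\Big\{|\alpha^2-\alpha'^2|,\frac{(\alpha-\alpha')^2}{\theta_j}\Big\}\ge(\alpha-\alpha')^2 .
\end{equation}
Carrying out the integration in $\xi_2$, we get
\begin{align*}
\chi_j&=\frac1{\ell_j^2}\iint_{\substack{\lambda,\lambda'\in L_j^*\\ \varphi(\lambda')<\varphi(\lambda)}}\int_{\varphi(\lambda')}^{\varphi(\lambda)}e^\eta\min\Big\{1,\frac{\eta-\varphi(\lambda')}{\theta_j}\Big\}d\eta\,d\lambda\,d\lambda'\\
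&\ge\frac c{\ell_j^2}\int_{L_j^*}\int_{L_j^*}m_j(\Psi(\lambda),\Psi(\lambda'))\,d\lambda\,d\lambda' .
\end{align*}
Let $\Psi_j$ be a median of $\Psi$ on $L_j$ for Lebesgue measure. Then
\begin{equation}\label{med}
m_j(\Psi_j,\Psi_{j+1})\le C\chi_j,\qquad\frac1{|L_j|}\int_{L_j}(\Psi-\Psi_j)^2d\lambda\le C\chi_j .
\end{equation}
Since $\nu_0(L_0)\ge c$, \eqref{norm} gives $\Psi_0\le C$.

For $j>0$, \eqref{mj} and \eqref{med} give $|\Psi_j-\Psi_0|\le C\sum_{0\le i<j}\sqrt{\chi_i}$. By the geometric decay in \eqref{masses} and Young's convolution inequality,
\begin{equation}\label{polar}
\sum_{j>0}\nu_s(L_j)(\Psi_j-\Psi_0)^2\le C\Sigma .
\end{equation}

For $j<0$ we claim that
\begin{equation}\label{equator}
(\Psi_j-\Psi_0)^2\le C\sum_{j\le i<0}\chi_i .
\end{equation}
Let $\alpha_i=\max\{\Psi_i,\Psi_0/2\}$, $e_i=\alpha_i-\Psi_0$ and $e^*=\max_{j\le i\le0}|e_i|$. Then $m_i(\alpha_i,\alpha_{i+1})\le C\chi_i$, $|e_i|\le\alpha_i$ and $|\Psi_i-\Psi_0|\le2|e_i|$. By \eqref{mj}, for $j\le i<0$,
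\[
|e_i^2-e_{i+1}^2|\le\min\big\{|\alpha_i^2-\alpha_{i+1}^2|,\ 2e^*|\alpha_i-\alpha_{i+1}|\big\}\le C\chi_i+Ce^*\sqrt{2^i\chi_i}.
\]
Let $S$ be the sum in \eqref{equator}. Since $e_0=0$, summation gives $(e^*)^2\le CS+Ce^*\sqrt S$, which proves the claim.

By \eqref{masses}, for $i<0$ we have $\sum_{j\le i}\nu_s(L_j)\le\frac C{1-s}\nu_s(L_i)$ and $\sum_{j\le i}\nu_0(L_j)\le C\nu_0(L_i)$. Also $\nu_0\le\nu_s$. Combining these facts with \eqref{med}--\eqref{equator}, we obtain
\[
\int(\Psi-\Psi_0)^2d\nu_s\le\frac{C\Sigma}{1-s},\qquad\int(\Psi-\Psi_0)^2d\nu_0\le C\Sigma .
\]
The lemma follows from \eqref{Sigma}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
By Lemma \ref{flat} we may assume that $r_0^2<1+\delta^2$. By Lemma \ref{capsule} and \eqref{ball}, it suffices to show that
\[
\mathcal L:=\int_{\rn}(1_F-1_{B^n})\,|x_n|^{-s}\big(1-\min\{|x|,R\}^{-\eps}\big)dx\le\tfrac25\cR .
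\]
In the coordinates \eqref{vol}, $\mathcal L=\omega_n\int\Xi(\varphi)\,d\nu_s$, where
\[
\Xi(\varphi)=\int_0^\varphi e^{(1-s/n)\eta}\big(1-\min\{e^{\eta/n},R\}^{-\eps}\big)d\eta .
\]
If $\Psi\le\max\{1,2\Psi_0\}$, then $\varphi\le C$, and
\[
\Xi(\varphi)\le\frac{C\eps}n\min\{\varphi^2,1\}\le\frac{C\eps}n(\Psi-1)^2.
\]
Otherwise, $\Xi(\varphi)\le2\eps\Psi^2\log R\le8\eps\delta^2(\Psi-\Psi_0)^2$. In both cases,
\[
\Xi(\varphi)\le C\eps\delta^2(\Psi-\Psi_0)^2+\frac{C\eps}n(\Psi_0-1)^2 .
\]
By \eqref{norm} and the triangle inequality, $(\Psi_0-1)^2\le\int(\Psi-\Psi_0)^2d\nu_0$. By \eqref{MB}, the total mass of $\nu_s$ is at most $C\sqrt n/(1-s)$. Lemma \ref{poincare} now gives
\[
\mathcal L\le\frac Cs\Big(\delta^2+\frac1{\sqrt n}\Big)\cR\le C\Big(\frac1{\log n}+\frac{\log n}{\sqrt n}\Big)\cR .
\]
For large $n$ this is at most $\frac25\cR$.
\end{proof}

\section{Small orders}\label{sec-small}

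Let $n\ge2$ be arbitrary. The notation of this section is independent of Sections \ref{sec-red} and \ref{sec-rev}. We write $\cD_s(E)$ as an integral against a positive measure that does not depend on $s$. The method is modeled on the semigroup arguments of Bakry and Ledoux \cite{BL} and of Mossel and Neeman \cite{MN} in Gauss space.

\subsection{The hyperbolic extension}
Let $|E|=\omega_n$. For $x\in\rn$ and $y>0$, let
\[
u(x,y)=(p_y*1_E)(x),\qquad p_y(x)=\frac{c_ny^n}{(|x|^2+y^2)^n},\qquad\int_{\rn}p_y=1.
\]
Then $0<u<1$ and $\Delta u=0$, where $\Delta=y^2(\Delta_x+\partial_y^2)-(n-1)y\partial_y$. Define $d=d(x,y)$ by
\[
u=U(d),\qquad U(d)=b_n\int_{-\infty}^d(\cosh r)^{-n}dr,\qquad U(\infty)=1.
\]
Below, $\nabla$ is the gradient in $(x,y)$. The first part of the next lemma is the Schwarz--Pick lemma for hyperbolic harmonic functions \cite{Bu,KPM}.

\begin{lem}\label{pick}
The function $g=1-y^2|\nabla d|^2$ is non-negative, and it vanishes if $E$ is a ball. Moreover, $ye^d\le1$.
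\end{lem}

\begin{proof}
For the first claim we may translate and dilate so that $(x,y)=(0,1)$. The stereographic projection $\Pi(w)=(2w,|w|^2-1)/(1+|w|^2)$ sends $p_1(w)dw$ to the uniform probability measure $d\theta$ on $\mathbb S^n$. Differentiating the kernel gives
\[
u=\int_{\Pi(E)}d\theta,\qquad\nabla u=n\int_{\Pi(E)}\theta\,d\theta .
\]
Among sets of given measure, caps maximize $|\int\theta\,d\theta|$. The cap $\{\theta_{n+1}<\tanh d\}$ has measure $U(d)$, and for it $n|\int\theta\,d\theta|=U'(d)$. Hence $|\nabla u|\le U'(d)$. Equality holds for balls, which are mapped to caps.

This cap is the image of the open ball of radius $e^d$, so $U(d)=\int_{e^dB^n}p_1$. Since $p_y$ is radially decreasing, $u(x,y)\le\int_{B^n}p_y=U(-\log y)$.
\end{proof}

\subsection{The weight}
For $q\in(0,1)$ and $\xi\in(-1,1)$, put
\[
z=1-\xi^2,\qquad N=n+2q,\qquad\mu=q(n-1+q),\qquad\kappa=\tfrac12(n-1-q)>0,
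\]
and let $\mathcal M=z\partial_\xi^2-N\xi\partial_\xi-\mu$. Then
\[
\mathcal Mz^k=2k(2k+N-2)z^{k-1}-(2k+q)(2k+n-1+q)z^k .
\]
Hence there are series $G_0=1+\sum_{k\ge1}\alpha_kz^k$ and $G_1=z^{\kappa+1}\sum_{k\ge0}\beta_kz^k$ with positive coefficients, convergent for $0<\xi\le1$, such that $\mathcal MG_0=0$ and $\mathcal MG_1=z^\kappa$. They extend to solutions on $(-1,1)$ and depend analytically on $q$.

On $(0,1)$ the function $z^{N/2}G_i'$ is strictly increasing, and it vanishes at $1$. So $G_i'(0)<0$. We define
\[
G=G_q=G_0-cG_1,\qquad c=G_0'(0)/G_1'(0)>0 .
\]
Then $G$ is even, $G(\pm1)=1$ and $\mathcal MG=-cz^\kappa$. At an interior minimum $\mu G\ge cz^\kappa$, so $G>0$.

\begin{lem}\label{shape}
On $[0,1)$, the functions $S=cz^\kappa/G$ and $G$ are non-increasing, and $\phi=-\xi G'/G$ is non-decreasing.
\end{lem}

\begin{proof}
The function $A=G/z^\kappa$ satisfies $zA''-(N+4\kappa)\xi A'+VA=-c$, where $V$ is the sum of $2\kappa(2\kappa+N-2)/z$ and a constant. Suppose that $A'<0$ on a maximal interval $(\xi_1,\xi_2)\subset(0,1)$. Since $A'(0)=0$ and $A(1^-)=\infty$, the derivative vanishes at both ends, and $A''(\xi_1)\le0\le A''(\xi_2)$. Hence $(VA)(\xi_1)\ge-c\ge(VA)(\xi_2)$. But then $V(\xi_1)<V(\xi_2)<0$ and $A(\xi_1)>A(\xi_2)>0$, which is a contradiction. So $S$ is non-increasing.

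The function $z^{N/2}G'$ vanishes at $0$ and $1$. Its derivative $z^{N/2-1}G(\mu-S)$ can change sign only from negative to positive. Hence $G'\le0$ and $\phi\ge0$. Finally,
\[
\frac z\xi\,\phi'=N\phi+\frac z{\xi^2}(\phi+\phi^2)+S-\mu .
\]
The right-hand side decreases as long as $\phi'<0$. So if $\phi'(\xi_0)<0$, then $\phi'\le-c_0\xi/z$ on $[\xi_0,1)$ for some $c_0>0$. This contradicts $\phi\ge0$.
\end{proof}

Let $m=\lfloor n/2\rfloor$, $a_0=1$ and
\[
a_k=\prod_{j=0}^{k-1}\frac{N+2j-1}{N+2j},\qquad Z=\sum_{k=1}^m\frac{a_k}{2k}z^k,\qquad W=-Z'=\xi\sum_{k=1}^ma_kz^{k-1}.
\]

\begin{lem}\label{Y}
The function $Y=\partial_q\log G$ satisfies $Y\le Z$.
\end{lem}

\begin{proof}
Let $L=\partial_q\log c-\frac12\log z-Y$. Differentiating $\mathcal MG=-cz^\kappa$ in $q$ gives
\begin{equation}\label{Yeq}
\frac{(z^{N/2}G^2Y')'}{z^{N/2-1}G^2}=N-1-2\phi-SL .
\end{equation}
By the series expansions, $Y\to0$ and $z^{N/2}Y'\to0$ at $\pm1$. So $L$ attains its minimum in $(-1,1)$. At that point $Y'=\xi/z$ and $Y''\le(1+\xi^2)/z^2$, and \eqref{Yeq} gives $SL\ge(N-2)/z$. Hence $L>0$ everywhere.

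The recursion for the $a_k$ gives $N\xi W-zW'=N-1-bz^m$, where $b=(N+2m-1)a_m$. Therefore $D=z^{N/2}G^2(Y'+W)$ satisfies $D(0)=D(1)=0$ and
\begin{equation}\label{Deq}
\frac{D'}{z^{N/2-1+m}G^2}=b-\frac{cz^{\kappa-m}L}G-2\phi\sum_{k=0}^ma_kz^{k-m}.
\end{equation}
Suppose that $D<0$ on a maximal subinterval of $(0,1)$. There $Y'<0$, so $L$ increases. By Lemma \ref{shape} and $\kappa\le m$, the right-hand side of \eqref{Deq} is non-increasing on this interval. But $D'$ must take a negative value and later a positive one. This contradiction shows that $Y'\ge Z'$ on $(0,1)$. Both functions are even and vanish at $1$, so $Y\le Z$.
\end{proof}

\begin{lem}\label{numbers}
Let $\psi=\Gamma'/\Gamma$. For $q\in[0,1]$ and $\xi\in[0,1]$,
\begin{equation}\label{tau}
\psi(n-1+q)-\psi\Big(\frac n2+q\Big)+\log\frac{1+\xi}2+Z(\xi)\le\frac1{\tau_n}.
\end{equation}
\end{lem}

\begin{proof}
For $n=2$ the left-hand side is at most $\frac12$. Let $n\ge3$. Since $\partial_qa_k\le\frac{2k}{N(N-1)}$, we have $\partial_qZ\le\frac m{N(N-1)}$. Since $\psi'(x)-1/x$ decreases,
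\[
\psi'\Big(\frac n2+q\Big)-\psi'(n-1+q)\ge\frac{n-2}{N(N-1)}.
\]
As $m\le n-2$, we may therefore take $q=0$. By the duplication formula, the left-hand side of \eqref{tau} is then
\begin{equation}\label{q0}
\log(1+\xi)+Z(\xi)-\int_0^1\frac{r^{n-2}}{1+r}\,dr .
\end{equation}
This is at most $\xi+\frac z2+\frac12\log m\le1+\frac12\log\frac n2\le\log(2\sqrt n)$.

Expression \eqref{q0} increases with $n$, so it remains to bound it by $1$ for $n=10$. In this case the integral exceeds $\frac1{18}$, and
\[
a_1=0.9,\quad a_2=0.825,\quad Z(0)<0.942,\quad\sum_{k=1}^5a_k>3.88,\quad\sum_{k=1}^5(k-1)a_k<7.23.
\]
Thus $W\ge\xi(3.88-7.23\xi^2)$ and $W\ge\xi(0.9+0.825z)$. Both lower bounds are concave. Checking endpoints gives $W\ge\frac45$ on $[\frac14,\frac12]$ and $W\ge\frac23$ on $[\frac12,1]$. Hence \eqref{q0} is non-increasing on $[\frac14,1]$. On $[0,\frac14]$,
\[
\log(1+\xi)+Z(\xi)\le(0.024+0.8\xi)+(0.942-1.82\xi^2)<1.054<1+\tfrac1{18}.\qedhere
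\]
\end{proof}

\subsection{A formula for the deficit}

\begin{prop}\label{formula}
Let $E$ be a bounded open set with smooth boundary and $|E|=\omega_n$. For $s\in(0,1)$,
\[
\cD_s(E)=\frac{s\,\Gamma(n-s)}{2\pi^{n/2}\Gamma(\frac n2+1-s)}\int_0^\infty\!\!\int_{\rn}\Big(\frac y{2\cosh d}\Big)^{n-s}G_{1-s}(\tanh d)\,g\,\frac{dx\,dy}{y^{n+1}}.
\]
\end{prop}

\begin{proof}
Let $w(d)=(2\cosh d)^{s-n}G_{1-s}(\tanh d)$. The equation for $G$ becomes
\[
w''+n\tanh(d)\,w'+s(n-s)w=-c_1U'(d)^2,\qquad c_1=c_1(n,s)>0 .
\]
Since $\Delta u=0$, we have $\Delta d=ny^2|\nabla d|^2\tanh d$. So $\Omega=w(d)$ satisfies
\begin{equation}\label{Omega}
\Delta\Omega+s(n-s)\Omega=s(n-s)g\Omega-c_1y^2|\nabla u|^2 .
\end{equation}
In this proof, constants may depend on $n$, $s$ and $E$. We have $\Omega\le C\min\{u,1-u\}^{(n-s)/n}$ and $|\Delta\Omega|\le C\Omega$. Locally in $y$, both functions are $O(|x|^{-2(n-s)})$, and hence integrable in $x$. Put $\Phi(\eta)=y^{-s}\int\Omega\,dx$, where $y=e^\eta$. Integrating \eqref{Omega} in $x$ gives, in the sense of distributions,
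\begin{equation}\label{Phi}
\Phi''-(n-2s)\Phi'=y^{-s}\int_{\rn}\big(s(n-s)g\Omega-c_1y^2|\nabla u|^2\big)dx .
\end{equation}

We have $\min\{u,1-u\}\le C(y/\operatorname{dist}(x,\partial E))^n$, and $u\le Cy^n|x|^{-2n}$ for large $|x|$. Since $n-s>1$, it follows that $\int\Omega\,dx\le Cy$ for small $y$. Thus $\Phi(-\infty)=0$. As $y\to\infty$, the identity $U(d)=\int_{e^dB^n}p_1$ shows that $ye^{d(yx,y)}\to(1+|x|^2)^{-1}$. By dominated convergence,
\[
(n-2s)\Phi(\infty)=(n-2s)\int_{\rn}\frac{dx}{(1+|x|^2)^{n-s}}=\frac{2\pi^{n/2}\Gamma(\frac n2+1-s)}{\Gamma(n-s)}.
\]
By Plancherel's theorem and scaling, $\iint y^{1-s}|\nabla u|^2dx\,dy$ is a multiple of $\int|\zeta|^s|\widehat{1_E}(\zeta)|^2d\zeta$. So it equals $c_2P_s(E)$, with $c_2=c_2(n,s)\in(0,\infty)$.

Test \eqref{Phi} with cut-off functions increasing to $1$, whose two transitions have a fixed shape and move to $\pm\infty$. In the limit,
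\[
c_1c_2P_s(E)=(n-2s)\Phi(\infty)+s(n-s)\int_0^\infty\!\!\int_{\rn}y^{-1-s}g\Omega\,dx\,dy .
\]
For the unit ball $g=0$, so $c_1c_2P_s(B^n)=(n-2s)\Phi(\infty)$. Dividing gives the formula.
\end{proof}

\begin{cor}\label{small}
Let $0<s<t<1$, $t\le\tau_n$, $0<|E|<\infty$ and $P_t(E)<\infty$. Then $\cD_s(E)\le\cD_t(E)$.
\end{cor}

\begin{proof}
First let $E$ be as in Proposition \ref{formula}, and write $q=1-s$ and $\xi=|\tanh d|$. The factor multiplying $g$ in that formula, including the constant in front, has logarithmic derivative in $s$ equal to
\[
\frac1s-\Big(\psi(n-1+q)-\psi\Big(\frac n2+q\Big)+\log\frac y{2\cosh d}+Y(\xi)\Big).
\]
By Lemma \ref{pick}, $y/(2\cosh d)\le(1+\xi)/2$. By Lemmas \ref{Y} and \ref{numbers}, the derivative is therefore at least $1/s-1/\tau_n$. Since $g\ge0$, the claim follows for such $E$.

In general, choose $f_j\in C_c^\infty(\rn)$ with $0\le f_j\le1$ and $f_j\to1_E$ in $W^{t,1}(\rn)$. After passing to a subsequence, for almost every $r\in(0,1)$ the sets $\{f_j>r\}$ are smooth and converge to $E$ in measure. The layer cake formula and Fatou's lemma give $\int_0^1\liminf_jP_t(\{f_j>r\})\,dr\le P_t(E)$. So for one such $r$ the lower limit is at most $P_t(E)$. Apply the first part to these sets, and use the lower semicontinuity of $P_s$.
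\end{proof}

\section{Proofs of the main theorems}\label{sec-proofs}

\begin{proof}[Proof of Theorem A and Theorem B]
Under the assumptions of Theorem B, Corollary \ref{small} gives $\cD_s(E)\le\cD_t(E)$. For $n\ge n_0$ we have $1/\log n<\tau_n$. So for a convex body $E=K$, Corollaries \ref{large} and \ref{small} together give the same inequality for all $0<s<t<1$.

Assume that $|E|=\omega_n$, and let $p=\frac{n-s}{n-t}>1$. By Bernoulli's inequality,
\[
\frac{P_s(E)}{P_s(B^n)}\le1+p(n-t)\cD_t(E)\le\big(1+(n-t)\cD_t(E)\big)^p=\Big(\frac{P_t(E)}{P_t(B^n)}\Big)^p .
\]
This is \eqref{conj}, and by \eqref{chord} it is also the inequality of Theorem A. Equality forces $\cD_t(E)=0$, so $E$ is a ball by the equality case of \eqref{iso}. Conversely, balls give equality by scaling.
\end{proof}

\begin{proof}[Proof of Theorem C]
Let $E_r=\{f>r\}$ for $r>0$, and $E_r=\{f<r\}$ for $r<0$. These sets have finite measure. If $f$ is log-concave, each of them is null or agrees with a convex body up to a null set. With $D_r(x,y)=|1_{E_r}(x)-1_{E_r}(y)|$,
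\[
|f(x)-f(y)|=\int_\tr D_r(x,y)\,dr .
\]
Apply Minkowski's integral inequality \cite[Theorem 2.4]{LL} in $L^p(|x-y|^{-n-s}dx\,dy)$, and then Theorem A or Theorem B. The left-hand side of \eqref{sob} is at most
\[
\int_\tr\big(2P_s(E_r)\big)^{1/p}dr\le\frac{(2P_s(B^n))^{1/p}}{2P_t(B^n)}\int_\tr2P_t(E_r)\,dr,
\]
and this is the right-hand side of \eqref{sob}.

Suppose that equality holds and $f\ne0$. Then the functions $D_r$ are proportional to each other for almost all $r$. They take only the values $0$ and $1$, so the non-zero ones coincide. Since the sets $E_r$ have finite measure, almost all the non-null ones agree with a single set $E$. Hence $f=c1_E$, and $E$ is a ball by the equality case of Theorem A or Theorem B. The converse follows by substitution.
\end{proof}

\end{document}
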